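\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\les{\lesssim}
\def\ges{\gtrsim}
\def\cof{\operatorname{cof}}
\def\dist{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1} [#2]\ }

\begin{document}
\title{Partial regularity for the singular set of optimal transportation maps onto perforated domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study the Brenier map from a convex subset of $\R^d$ onto a convex set with uniformly convex holes, for H\"older continuous densities. We prove that, outside a compact set of Hausdorff dimension strictly less than $d-1$, the singular set is a $C^{2,\gamma}$ hypersurface and the map is $C^{1,\gamma}$ up to it from both sides. Both are smooth if the data are. The main difficulty comes from the points where the discontinuity closes up. Near most of them, an energy estimate reduces the problem to the plane, where we classify the blow-ups and obtain a rate by harmonic approximation.
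\end{abstract}

\section{Introduction}

Let $d\ge2$ and $\alpha\in(0,1)$, and let $E,F_0\subset\R^d$ be bounded, open and convex. Let $K\subset F_0$ be a finite union of disjoint compact convex bodies with $C^{2,\alpha}$ boundaries and positive principal curvatures, and put $F:=F_0\setminus K$. Given positive probability densities $\rho_0\in C^{0,\alpha}(\overline E)$ and $\rho_1\in C^{0,\alpha}(\overline F)$, let $T=\nabla u$, with $u$ convex, be the minimizer of
\[
 \min_{T\sharp\rho_0=\rho_1}\int_E|T(x)-x|^2\rho_0(x)dx .
\]
In order to open the holes, $T$ has to tear $E$ along the set
\[
 \Sigma:=\{x\in E\ :\ \partial u(x)\subset K\}.
\]
We call $x\in\Sigma$ {\it regular} if, near $x$ and for some $\gamma>0$, the set $\Sigma$ is a $C^{2,\gamma}$ hypersurface and the restrictions of $T$ to its two sides extend to $C^{1,\gamma}$ diffeomorphisms with different values at $x$. We write $\Sigma_0$ for the set of the remaining points of $\Sigma$.

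\begin{theorem}\label{theo:main}
The sets $\Sigma_0\subset\Sigma\subset E$ are compact, $T$ is a locally $C^{1,\alpha}$ diffeomorphism of $E\setminus\Sigma$ onto $F$, and there exists $\delta=\delta(d,\alpha)>0$ such that
\[
 \dim_{\mathcal H}\Sigma_0\le d-1-\delta .
\]
The points of $\Sigma_0$ at which $u$ is not differentiable form a set of dimension at most $d-\frac32$. If $\partial K$, $\rho_0$ and $\rho_1$ are $C^\infty$, then near every regular point so are $\Sigma$ and the two extensions of $T$.
\end{theorem}

The theorem rests on a regularity criterion, stated in terms of the dual potential $v(y):=\sup_{x\in E}(x\cdot y-u(x))$. For $y\in\partial K$ consider the section
\[
 S_h(y):=\{\zeta\ :\ v(y+\zeta)+v(y-\zeta)-2v(y)<h\}.
\]
Let $t(y,h)$ be its extent in the direction normal to $\partial K$, and $b_1(y,h)$ the longest semi-axis of its intersection with the tangent plane. We call $y$ {\it degenerate} if the sections keep seeing the curvature of $\partial K$, that is, if
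\[
 \limsup_{h\to0}\frac{b_1(y,h)^2}{t(y,h)}>0 .
\]

\begin{theorem}\label{theo:crit}
Let $x_0\in\Sigma$. If $\partial u(x_0)$ has dimension at most one and contains no degenerate point, then $x_0$ is regular.
\end{theorem}

For non-convex targets, the Brenier map is smooth outside a closed null set. This is due to Figalli \cite{F10} in the plane and to Figalli and Kim \cite{FK} in general; see \cite{DF15} for general costs and \cite{GO} for a variational proof. The problem of describing this null set was raised in \cite{DF14}. For smooth domains, Chen, Li, Li, Liu and Wu \cite{CLLLW} recently proved that its dimension is at most $d-1$. The next question is whether it is a smooth hypersurface up to a set of lower dimension, as is known for instance for minimizers of the Mumford--Shah functional \cite{David}. Positive answers are available when the target is made of two separated convex sets \cite{KM,CL} and when it is a polygon \cite{CLL} (see the references in \cite{CLLLW} for polyhedra). In the plane, the discontinuity set consists of $C^1$ curves up to a countable set \cite{Yu,F10}; see \cite{McR} for its closure. Planar domains with convex holes were studied by Mooney and Rakshit \cite{MR}, who proved Sobolev estimates for $v$. To our knowledge, Theorem \ref{theo:main} is the first result in dimension $d\ge3$ with a closed exceptional set of dimension less than $d-1$ for a target with curved concave boundary.

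It does not settle the question completely. We expect the optimal bound for smooth data to be $d-2$, whereas our $\delta$ is small and not explicit, and we do not treat boundaries with saddle points.

The obstacle is visible on the solution
\begin{equation}\label{eq:model}
 v(z)=\tfrac13(z_1^2-2z_d)_+^{3/2}+\tfrac12(z_2^2+\dots+z_{d-1}^2)
\end{equation}
of $\det\nabla^2v=\1_{\{2z_d<z_1^2\}}$, whose planar part is familiar from the Monge--Amp\`ere obstacle problem \cite{Sa05,HTW}. All its boundary points are degenerate, so one cannot hope to show that degenerate points are rare in $\partial K$. Covering their images by the images of sections, as in \cite{CLLLW}, gives exactly the dimension $d-1$. We gain on this count in three ways (Proposition \ref{prop:cover}). Sections with two long tangential axes are cheap to cover. In the other sections $K$ is close to a cylinder, and the logarithm of the determinant of $\nabla^2v$ along the rulings has bounded Dirichlet energy, so that few subsections carry much energy. In the remaining subsections, the partial Legendre transforms of $v$ along the rulings almost solve a planar problem. For that problem we show that \eqref{eq:model} is the only degenerate blow-up and that it is approached at a polynomial rate (Proposition \ref{prop:planar}). Since the gradient of the planar model is constant on the hole, the images of degenerate points cluster, which is the third gain.

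Section \ref{sec:not} fixes the notation. Section \ref{sec:prelim} contains facts on sections and the analysis of the cylindrical and planar problems. Theorems \ref{theo:crit} and \ref{theo:main} are proved, in this order, in Section \ref{sec:proofs}.

\section{Notation}\label{sec:not}

We write $f\les g$ for $f\le Cg$, and $f\sim g$ if also $g\les f$. The constants $C$ and $c$ may depend on the data, but not on the point or the scale under consideration. For convex sets containing the origin, $S\sim S'$ means $cS\subset S'\subset CS$. An open convex set $\Omega$ is {\it normalized} if $\Omega\sim B_1$, and $S^\circ$ is the polar of $S$. For $z\in\R^d$ we put $\pi z:=(z_1,z_d)$ and $z'':=(z_2,\dots,z_{d-1})$, and we let $Y:=\ker\pi$.

For a convex function $w$, we denote by $\mu_w$ its Monge--Amp\`ere measure and by $S_h(y)$ its sections, defined as above. We set $w_y(\zeta):=w(y+\zeta)-w(y)-x\cdot\zeta$, where $x\in\partial w(y)$. A {\it contact set} is the set on which $w$ agrees with a supporting affine function. We say that $w$ is {\it bent} at $y$ if $y$ is not the midpoint of a segment on which $w$ is affine. This holds at the extreme points of contact sets. The total variation of a measure is written $\|\cdot\|$.

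\section{Preliminaries}\label{sec:prelim}

We use the following classical facts, see \cite{F17,C92b,C96}. In the first three, $\Omega$ is normalized.
\begin{itemize}
\item[(F1)] If $w=0$ on $\partial\Omega$, then $|w(z)|^d\les\dist(z,\partial\Omega)\mu_w(\Omega)$ and $\mu_w(\frac12\Omega)\les\sup|w|^d$. A convex set on which $0\le w\le h$ and $\mu_w\ges dz$ has volume $\les h^{d/2}$.
\item[(F2)] If $w=\tilde w$ on $\partial\Omega$, then $\sup|w-\tilde w|\les\|\mu_w-\mu_{\tilde w}\|^{1/d}$.
\item[(F3)] (Pogorelov) Let $w=0$ on $\partial\Omega$ and $\mu_w=f\,dz$ with $0\le f\les1$. If $f$ is constant in the direction of a unit vector $e$, then $\partial_{ee}w\le C(\sigma)$ on $\{w<-\sigma\}$. If $f$ is smooth and positive, $w$ is smooth. If $f\sim1$ is constant, then $\nabla^2w\sim Id$ and $|\nabla^3w|\les1$ on compact subsets.
\item[(F4)] (Caffarelli) A strictly convex solution of $\det\nabla^2w=f(z,\nabla w)\sim1$ is locally $C^{2,\alpha}$ if $f\in C^{0,\alpha}$. It is smooth, or analytic, if $f$ is.
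\item[(F5)] If the graph of $w:\R^d\to\R$ contains no line, then for all $y$ and $h$ there is an affine $L$ with $L(y)=w(y)+h$ such that $Z_h(y):=\{w<L\}$ is bounded and has barycenter $y$. In particular $y-Z_h(y)\subset d\,(Z_h(y)-y)$.
\end{itemize}
We only use (F5) for small sections, so it also applies to functions defined locally. By the last inclusion, $w_y\le(d+1)h$ on $Z_h(y)-y$. Conversely, if $\zeta\in S_h(y)$ then $y+\zeta$ or $y-\zeta$ lies in $Z_h(y)$. Hence $Z_h(y)-y\sim S_h(y)$. Convexity and the bound $0\le w_y<h$ on $S_h(y)$ give
\begin{equation}\label{eq:nest}
 S_h(y)\subset S_{H}(y)\subset\tfrac Hh S_h(y)\quad\text{for }h\le H,
\end{equation}
and, for $y'\in y+\frac12S_h(y)$ and $x\in\partial w(y)$,
\begin{equation}\label{eq:engulf}
 S_h(y')\sim S_h(y),\qquad \partial w(y')\subset x+2hS_h(y)^\circ .
\end{equation}
(For the inclusion $S_h(y')\subset CS_h(y)$, write $y\pm\zeta/2$ as the midpoint of $y'\pm\zeta$ and $2y-y'$.)

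If $w$ is bent at $y$, the diameter of $S_h(y')$ tends to zero as $(y',h)\to(y,0)$. In particular $y\in\operatorname{spt}\mu_w$ by (F1). Assume in addition that $\mu_w\les dz$ near $y$, and that $\mu_w\ges dz$ on $y+B^-$, where $B^-$ is a closed half-ball centered at the origin. Then for small $h$,
\begin{equation}\label{eq:vol}
 |S_h(y)|\sim h^{d/2}\qquad\text{and}\qquad\{w_y<h\}\cap B^-\subset CS_h(y).
\end{equation}
The first claim is (F1) on $Z_h(y)$. For the second, apply the volume bound in (F1) to the convex hull of $S_h(y)\cap B^-$ and a point of $\{w_y<h\}\cap B^-$.

The next lemma is a local form of Caffarelli's argument in \cite{C92b}.

\begin{lemma}\label{lem:loc}
Let $w$ be bent at $y\in\overline G$. Assume that near $y$ we have $\mu_w\sim\1_Gdz$, and that $G$ or its complement is convex there. If $[y,y+e]\subset\overline G$ with $e\neq0$, then $w$ is not affine on this segment, and $s\mapsto w(y+se)$ is differentiable at $0$. In particular, $w$ is differentiable at $y$ if the complement of $G$ is convex near $y$.
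\end{lemma}
\begin{proof}
We may assume $y=0$, $w\ge0$ and $w(se)=o(s)$ as $s\downarrow0$. Let $N=4(d+1)$. If one of the claims fails, then for every $\eps\in(0,1)$ there are arbitrarily small $s,h$ with $w(Nse)\le h/2$ and $w(-\eps se)\ge Nh$. Let $Z=Z_h(se)=\{w<L\}$. On $Z$ we have $0\le L<Nh$, so $-\eps se\notin Z$. Since $se$ is the barycenter, also $Nse\notin Z$. Thus $L(Nse)\le h/2<h\le L(se)$, which gives $(L-w)(0)\ge h$. After normalizing $Z$, the origin is at distance $\les\eps$ from $\partial Z$. Let $Z'$ be the dilation of $Z$ by $\frac12$ about $se\in\overline G$. The assumption on $G$ gives $\mu_w(Z)\les\mu_w(Z')$, so (F1) yields $h^d\les\eps h^d$. This is false for small $\eps$.
\end{proof}

A {\it cylindrical solution} is a convex function $w$ on a normalized set $\Omega$, vanishing on $\partial\Omega$, such that
\begin{equation}\label{eq:cyl}
 \mu_w=a\1_Gdz,\qquad G=\{\theta>0\},\qquad\theta(z)=q(\pi z)-z_d,
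\end{equation}
where $a\sim1$ is a constant and $q\ge0$ is a quadratic form on $\R^2$.

\begin{lemma}\label{lem:cyl}
A cylindrical solution is differentiable on $\overline G\cap\Omega$ and is not affine on any segment of this set. There is $\beta=\beta(d)\in(0,1)$ such that for $z\in\partial G\cap\frac12\Omega$, $h\le c$ and $\vt\le1$,
\begin{equation}\label{eq:doubling}
 c\vt^{1-\beta}S_h(z)\subset S_{\vt h}(z)\subset C\vt^\beta S_h(z).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $w$ is affine on a segment $I\subset\overline G\cap\Omega$ with midpoint $z$. Choose a closed half-space $\Pi$, invariant under $Y$, with $I\subset\Pi\subset\overline G$.

Assume first that $I$ is not parallel to $Y$. Take $e$ transversal to $I+Y$ with $\Pi+e\subset\Pi$, and subtract a supporting function so that $w(z+se)=o(s)$ as $s\downarrow0$. By (F3), the set $\{w<h\}\cap\Pi$ contains $I$, a ball of radius $c\sqrt h$ in $z+Y$, and a segment of length $h/o(1)$ in the direction $e$. Its volume is at least $h^{d/2}/o(1)$, contradicting (F1).

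Therefore, if $\mathcal C\supset I$ is a contact set, $\mathcal C\cap\Pi$ lies in $z+Y$, and so is a face of $\mathcal C$. On this face $w$ attains its negative minimum at an extreme point, which lies in $\Omega$. This contradicts Lemma \ref{lem:loc}. The same lemma now gives differentiability.

The class of cylindrical solutions is compact once we include $G=\R^d$, which arises when $|q|\to\infty$. Hence, uniformly in the class, $B_{h/o(1)}\subset S_h(z)\subset B_{o(1)}$ as $h\to0$. Normalizing $Z_h(z)$ produces again a cylindrical solution, with dimensional constants. Thus $2\vt S_h(z)\subset S_{\vt h}(z)\subset\frac12S_h(z)$ for some $\vt=\vt(d)$, and \eqref{eq:doubling} follows by iteration.
\end{proof}

For the rest of this section $d=2$. A {\it planar solution} is a convex function $W$ on a disc $B_R$, $R\sim1$, with $|W|\les1$, which satisfies \eqref{eq:cyl} with $|q|\les1$. In the plane, the first part of the previous proof does not use the boundary values. Hence $W$ is not affine on any segment of $\overline G$, it is differentiable on $\overline G$, and it is analytic in $G$. We put
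\[
 p(z):=\max\{(-x_2)_+\ :\ x\in\partial W(z)\}.
\]
The following maximum principle is of $P$-function type (see \cite{Sperb} for this method).

\begin{lemma}\label{lem:max}
Let $W\ge0$ satisfy \eqref{eq:cyl} near a closed disc on which $\partial_2\theta\le0$. Let $U$ be open and compactly contained in the interior of this disc, and let $l$ be affine with $\partial_2l<0$. If $l\,p^3\le W$ on $\partial U$, then $l\,p^3\le W$ in $U$.
\end{lemma}
\begin{proof}
By (F2) and (F4) we can approximate $W$ by smooth solutions of $\det\nabla^2W=\chi(\theta)$ with $\chi>0$ non-decreasing. After adding a small constant, these are positive and satisfy the inequality on $\partial U$. It thus suffices to show that, for such a function, $\log l+3\log p-\log W$ has no local maximum in $\{l>0,\,p>0\}$.

Let $M=\nabla^2W$ and $\mathcal L=M^{-1}:\nabla^2$. Differentiating the equation gives $\mathcal Lp\ge0$. At a critical point,
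\[
 -\frac3pMe_2=\frac{\nabla W}W-\frac{\nabla l}l,\qquad\text{so that}\qquad\frac{3M_{22}}{p^2}=\frac1W+\frac{\partial_2l}{lp}.
\]
At this point $\mathcal L(3\log p)\ge-3M_{22}/p^2$, while
\[
 \mathcal L(\log l-\log W)=-\frac2W-\frac3pe_2\cdot\Big(\frac{\nabla W}W+\frac{\nabla l}l\Big)=\frac1W-\frac{3\partial_2l}{lp}.
\]
The sum is at least $-4\partial_2l/(lp)>0$.
\end{proof}

We set $f(\theta):=\frac13(2\theta)_+^{3/2}$ and $W_*:=f(\frac12z_1^2-z_2)$.

\begin{lemma}\label{lem:liouville}
Let $G=\{z_2<\frac12z_1^2\}$ and let $W$ be convex on $\R^2$ with $\mu_W=\1_Gdz$. If $cp^3\le W\le C(|z_1|^3+|z_2|^{3/2})$, then $W=W_*$.
\end{lemma}
\begin{proof}
\step1{Rigidity} Assume that $W\ge mp^3$ in $G$ for some $m>0$, with equality at a point of $G$. We claim that $m=\frac13$ and $W=W_*$. By strict convexity $W>0$ in $G$, so $p>0$ at this point. Nearby, $Z=W-mp^3$ solves $\mathcal LZ+\frac2p\partial_2Z=0$. By the strong maximum principle and analyticity, $W=m(-\partial_2W)^3$ in $G$. Hence $W=k(g(z_1)-z_2)^{3/2}$ in $G$, with $k$ constant, $g\ge\frac12z_1^2$ and $g(0)=0$. The equation reads $\frac98k^2g''=1$, so $g=\frac b2z_1^2$ with $b\ge1$.

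If $b>1$, then $\nabla W(G)$ has the form $\{x_2<0,\ |x_1|<Cx_2^2\}$. This is impossible: the set differs from $\partial W(\R^2)$ by a null set, and $\partial W(\R^2)$ contains the interior of its convex hull. So $b=1$ and $W=W_*$ in $G$, and by convexity everywhere.

\step2{An alternative} Let $W_j(z)=s_j^{-3}W(s_jz_1,s_j^2z_2)$ converge to $W_\infty$, and let $U=(-2,2)\times(-1,1)$. Assume that $W_j\ge(m-o(1))p_j^3$ locally uniformly, with $m>0$. We claim that either $m=\frac13$ and $W_\infty=W_*$, or there is $\sigma>0$ such that $W_j\ge(m+\sigma)p_j^3$ in $B_{1/2}$ for large $j$.

Indeed, in the absence of the first alternative, Step 1 gives $W_\infty>mp_\infty^3$ in $G$. The bottom and the lateral sides of $U$ are compact in $G$. So for small $\sigma$ and large $j$, the function $l=m-\sigma+4\sigma(1-z_2)$ satisfies $lp_j^3\le W_j$ on these sides. It does so on the top side too, where $l=m-\sigma$. Lemma \ref{lem:max} proves the claim.

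\step3{Conclusion} Let $m_\infty=\inf W/p^3$ and $m_0=\liminf_{z\to0}W/p^3$. Both are positive. They are finite because limits of rescalings have $p\not\equiv0$. Step 2 with $s_j\to\infty$ and $m=m_\infty$ gives $m_\infty=\frac13$. With $s_j\to0$ and $m=m_0$ it gives $m_0=\frac13$. Finally, with $s_j=1$ and $m=\frac13$, the second alternative would contradict $m_0=\frac13$.
\end{proof}

We now linearize around $W_*$, in the spirit of \cite{Sa07,DS}. On $\overline G$ we use the coordinates $(z_1,\lambda)$, where $\lambda=\sqrt{2\theta}$, and we write $B^+_s=\{z_1^2+\lambda^2<s^2,\ \lambda\ge0\}$.

\begin{lemma}\label{lem:lin}
Let $\eps_j\to0$, $0\le\sigma_j=o(\eps_j)$ and $\theta_j=\frac12z_1^2+\sigma_jz_2^2-z_2$. Let $W_j\ge0$ be convex on $B_2$, with $\mu_{W_j}=\1_{\{\theta_j>0\}}dz$ and $|W_j-f(\theta_j)|\le\eps_j$ on $B_1^+$. Then a subsequence of $\phi_j:=(W_j-f(\theta_j))/\eps_j$ converges uniformly on $B_{1/2}^+$ to a function whose even extension in $\lambda$ is harmonic.
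\end{lemma}
\begin{proof}
Let $P$ be a polynomial in $(z_1,\lambda^2)$, let $k\ge0$, and set $\Phi_j=f(\theta_j+k\eps_j)+\eps_jP$. Write $\Delta=\partial_{z_1}^2+\partial_\lambda^2$ for the Laplacian in the new coordinates. We use $\det(A+\eps B)=\det A+\eps\cof A:B+\eps^2\det B$ and $f'f''=1$ to find, uniformly in $B_1^+\cap\{\lambda>0\}$,
\begin{equation}\label{eq:barrier}
 \det\nabla^2\Phi_j=1+\frac{\eps_j}{\sqrt{2(\theta_j+k\eps_j)}}\big(\Delta P+o(1)\big).
\end{equation}
In $\{\lambda>0\}$ we have $W_j\to W_*$ locally smoothly. By linear elliptic estimates and the same computation, a subsequence of $\phi_j$ converges there to a harmonic function. Let $\phi^*$ and $\phi_*$ be the even extensions of the upper and lower relaxed limits of $\phi_j$. It is enough to show that $\phi^*$ is subharmonic and $\phi_*$ is superharmonic. They agree almost everywhere, so they then coincide with one harmonic function, and the convergence is uniform. We only need to test at points of $\{\lambda=0\}$, with quadratic polynomials $P$ that are even in $\lambda$.

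Suppose that $\phi^*-P$ has a strict local maximum at such a point and $\Delta P<0$. With $k=0$, the function $W_j-\Phi_j$ has a local maximum relative to $\{\theta_j\ge0\}$ nearby. By \eqref{eq:barrier}, it lies on $\{\theta_j=0\}$. The tangent line at this point is contained in $\{\theta_j\ge0\}$, and along it $f(\theta_j)$ vanishes to third order. The second derivative of $\Phi_j$ along the line is thus a positive multiple of $\Delta P+o(1)<0$. This contradicts the convexity of $W_j$.

Suppose that $\phi_*-P$ has a strict local minimum and $\Delta P>0$. Note that $(\Phi_j-f(\theta_j))/\eps_j\to P+k\lambda$ uniformly. For small $k>0$, the minimum of $W_j-\Phi_j$ over a fixed half-disc is therefore attained at a point $z$ close to the center. By \eqref{eq:barrier}, $\nabla^2\Phi_j$ is positive with determinant larger than one, so $\theta_j(z)=0$. Consequently
\begin{equation}\label{eq:slope}
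 -\partial_2W_j(z)\ge\sqrt{k\eps_j}.
\end{equation}
Let $N$ be the affine function measuring the height above the tangent line to $\{\theta_j=0\}$ at $z$. Consider the cap $\{\theta_j\le0,\ N\le c\}$, with $c$ small, and the affine function
\[
 L(z')=W_j(z)+\eps_j\partial_{z_1}P(z)(z_1'-z_1)-\Lambda\eps_jN(z').
\]
Let $\Lambda$ be large, independently of $j$. Then $L\le W_j$ on the curved side of the cap by the minimality of $z$, and $L\le0\le W_j$ on its straight side. Since $\mu_{W_j}=0$ in the cap, $L\le W_j$ there. As $L(z)=W_j(z)$, we get $\partial_2W_j(z)\ge-C\eps_j$, contradicting \eqref{eq:slope}.
\end{proof}

For a planar solution and $z\in\partial G$ we define
\[
 t_W(z,h):=\sup_{\zeta\in S_h(z)}\nabla\theta(z)\cdot\zeta,\qquad\kappa_W(z,h):=\frac1{t_W(z,h)}\sup_{S_h(z)}q .
\]

\begin{proposition}\label{prop:planar}
Let $W$ be a planar solution. Then $t_W(z,h)\ges h^{2/3}$ for $z\in\partial G\cap B_c$ and $h\le c$.

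Given $\kappa_0>0$ and a small $r>0$, let $X$ be the set of slopes of affine functions $L$ such that $L\le W+r^3$, and $L(z)\ge W(z)-r^3$ at some $z\in\partial G\cap B_c$ with $\kappa_W(z,2r^3)\ge\kappa_0$. Then $X$ is covered by $C(\kappa_0)r^{-1/2}$ discs of radius $r^{3/4}$.
\end{proposition}
\begin{proof}
\step1{The shape of the sections} After a bounded affine change of variables, we may assume $z=0$, $W(0)=0$ and $W\ge0$. Fix $\varrho\sim1$ with $\partial_2\theta<0$ in $B_{3\varrho}$. By strict convexity and compactness, $W\ge c$ on $\partial B_\varrho\cap\{z_2\le c\}$. Lemma \ref{lem:max}, with $l$ a small multiple of $c-z_2$, gives
\begin{equation}\label{eq:p3}
 p^3\les W\quad\text{near }0 .
\end{equation}
Integrating, $W(0,-s)\les s^{3/2}$. By \eqref{eq:vol}, $S_h$ contains $ch^{2/3}e_2$, and hence $|\zeta_1|\les h^{1/3}$ on $S_h$. Thus $t_W\ges h^{2/3}$ and
\begin{equation}\label{eq:kappaW}
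 \kappa_W(0,h)\les\frac{q(e_1)h^{2/3}+|q|t_W^2}{t_W}\les|q| .
\end{equation}
Normalizing $S_H$ gives a planar solution whose quadratic form has size $\sim\kappa_W(0,H)\les1$. Applying \eqref{eq:kappaW} to it shows $\kappa_W(0,h)\les\kappa_W(0,H)$ for $h\le H\le c$.

Assume now that $\kappa_W(0,2r^3)\ge\kappa_0$, and let the constants depend on $\kappa_0$. Then $\kappa_W(0,h)\ges1$ for $2r^3\le h\le c$. Since $t_W\to0$ uniformly with $h$, \eqref{eq:kappaW} gives $q(e_1)\ges1$ and $t_W\les h^{2/3}$. Comparing volumes,
\begin{equation}\label{eq:box}
 S_{s^3}\sim[-s,s]\times[-s^2,s^2]\qquad\text{for }r\le s\le c .
\end{equation}

\step2{Decay} After another bounded change of variables, $a=1$ and $\theta=\frac12z_1^2+\sigma z_2^2-z_2$ with $0\le\sigma\les1$. Define
\[
 \eps(s):=s+s^{-3}\sup_{B_s^+}|W-f(\theta)| .
\]
By \eqref{eq:p3} and \eqref{eq:box}, every limit of functions $s^{-3}W(sz_1,s^2z_2)$ with $s\to0$ and $s/r\to\infty$ satisfies the assumptions of Lemma \ref{lem:liouville}. So $\eps(s)$ is as small as we wish for $s\in[\Lambda r,1/\Lambda]$, provided $\Lambda$ is large.

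Let $\phi=\sum_ka_k\mathrm{Re}(z_1+i\lambda)^k$ be a limit in Lemma \ref{lem:lin} with $\phi(0)=0$. Since $\phi\ge0$ on $\{\lambda=0\}$, we have $a_0=a_1=0$ and $|a_3|\vt^3\le a_2\vt^2+C\vt^4$. Moreover $a_2\les\vt^{-4}\sup_{B^+_{\vt^2}}|\phi|$. Hence
\[
 \sup_{B^+_\vt}|\phi|\les\vt^4+\vt^{-2}\sup_{B^+_{\vt^2}}|\phi| .
\]
By Lemma \ref{lem:lin} and compactness, for every small $\vt$ we obtain
\[
 \eps(\vt s)\le C_0\vt\big(\eps(s)+\eps(\vt^2s)\big)
\]
as soon as $\eps(s)$ is small enough, where $C_0$ is independent of $\vt$. Fix $\vt$ with $C_0(\vt^{1/2}+\vt^{3/2})<1$. Then $s^{1/2}+(r/s)^{1/2}$ satisfies the opposite inequality. The discrete maximum principle gives $\eps(s)\les s^{1/2}+(r/s)^{1/2}$ for $r\le s\le c$.

\step3{Conclusion} Take $s=\sqrt r$. By Step 2, $0\le W\les s^{7/2}$ on an arc of $\partial G$ of length $\sim s$ centered at $z$, and hence on its convex hull. If $z'$ is another point with $\kappa_W(z',2r^3)\ge\kappa_0$ and $|z-z'|\le cs$, the two convex hulls share a disc of radius $\sim s^2$. Therefore $|\nabla W(z)-\nabla W(z')|\les s^{3/2}=r^{3/4}$. Finally, by \eqref{eq:box} at the scale $r$, the slope of $L$ is within $Cr$ of $\nabla W(z)$. It remains to cut $\partial G\cap B_c$ into arcs of length $cs$.
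\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Since $E$ is convex, \cite{C92a} gives
\[
 \mu_v=\frac{\rho_1}{\rho_0(\nabla v)}\1_Fdy\qquad\text{in }\R^d .
\]
For $x\in E$, the set $\partial u(x)$ is the contact set of $v$ with slope $x$. Contact sets contain no line, and their extreme points lie in $\overline F$.

Let $y\in\partial K$ be a point where $v$ is bent, and thus differentiable by Lemma \ref{lem:loc}. Let $\nu$ be the unit normal at $y$ pointing into $K$, and let $\varphi$ be the signed distance to $\partial K$, positive in $F$. We denote by $D$ the diameter of $S_h(y)$, and by $b_1\ge\dots\ge b_{d-1}$ the semi-axes of the John ellipsoid of $S_h(y)\cap\nu^\perp$. We put
\[
 t:=\sup_{\zeta\in S_h(y)}\nu\cdot\zeta,\qquad\kappa:=D^2/t .
\]
Let $A$ be a linear map sending $e_1,\dots,e_{d-1}$ to these semi-axes and $e_d$ to a point of $\overline{S_h(y)}$ of height $t$. Then $AB_1\sim S_h(y)$, and by \eqref{eq:vol},
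\begin{equation}\label{eq:product}
 t\,b_1\cdots b_{d-1}\sim h^{d/2}.
\end{equation}
The quadratic form $q(z):=\frac1{2t}Az\cdot\nabla^2\varphi(y)Az$ is non-negative, and by the uniform convexity of $K$,
\begin{equation}\label{eq:q}
 |Az|^2\sim t\,q(z)+t^2z_d^2,\qquad\text{so that}\qquad\kappa\sim|q|+t .
\end{equation}
With $Z_h(y)=\{v<L\}$, we call $\tilde v:=h^{-1}(v-L)(y+A\,\cdot)$ the {\it normalization} of $v$ at $(y,h)$. It is defined on the normalized set $\Omega=A^{-1}(Z_h(y)-y)$. In these coordinates $F$ becomes $\{z_d<(1+O(D^\alpha))q(z)\}$, and $|\nabla v-\nabla v(y)|\les h|A^{-1}|/\dist(z,\partial\Omega)$. Hence, for a constant $a\sim1$,
\begin{equation}\label{eq:error}
 \|\mu_{\tilde v}-a\1_{\{z_d<q\}}dz\|\les D^\alpha+(h|A^{-1}|)^\alpha .
\end{equation}
Since $v$ is bent and differentiable at $y$, both $D$ and $h|A^{-1}|$ tend to zero with $h$. This holds uniformly on compact sets of such points.

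The first part of the next lemma adapts an observation of \cite{MR}: a hole which is thin in a section does not affect the solution.

\begin{lemma}\label{lem:sections}
Let $\Gamma\subset\partial K$ be a compact set of points at which $v$ is bent. For $y\in\Gamma$, small $h$ and every $\eps>0$,
\begin{equation}\label{eq:apriori}
 D^2\les t,\qquad b_{d-1}\ge c_\eps h^{1/2+\eps},\qquad t\,b_1\le C_\eps h^{1-\eps},\qquad t\le C_\eps h^{1/2-\eps}.
\end{equation}
\end{lemma}
\begin{proof}
If $\kappa$ is large, $\Omega\cap\{z_d\ge q\}$ has small volume. By \eqref{eq:error} and (F2), $\tilde v$ is then close to a solution of $\det\nabla^2w=a$. By (F3), for any fixed $\vt$ we get $S_{\vt h}\sim\sqrt\vt S_h$, with constants independent of $\vt$. For a suitable $\vt$ we thus have $\kappa(\vt h)\le\frac12\kappa(h)$ whenever $\kappa(h)$ is large. In any case $\kappa(h')\le\kappa(h)/\vt$ for $h'\in[\vt h,h]$, by \eqref{eq:nest}. So $\kappa$ stays bounded.

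Let $\varrho(h)$ be the minimum of $\sqrt h$ and the inradius of $S_h\cap\nu^\perp$. For a unit vector $e\perp\nu$, the vector $z=\varrho(h)A^{-1}e$ is bounded and satisfies $z_d=0$ and $q(z)\les h/t\to0$. Along any convergent sequence with $h\to0$, the limit of $\{z_d<q\}$ is therefore invariant in the direction $\lim z$. By (F3), for each fixed $\vt$ and small $h$ we get $\varrho(\vt h)\ge c\sqrt\vt\varrho(h)$, with $c$ independent of $\vt$. Choosing $\vt^\eps\le c$ and iterating gives the second bound. The other two follow from \eqref{eq:product}.
\end{proof}

\begin{lemma}\label{lem:contact}
The function $v$ is bent at every point of $\partial K$, we have $\Sigma=\nabla v(\partial K)$, and $T$ is a locally $C^{1,\alpha}$ diffeomorphism of $E\setminus\Sigma$ onto $F$. A contact set which meets $K$ is contained in $K$.
\end{lemma}
\begin{proof}
Suppose that a contact set meets $F$ and is not a point. Choose an extreme point $y$ of it and another of its points $z\in F$. Lemma \ref{lem:loc} forces $y\in\partial K$, and $[y,z]$ enters $K$ transversally. The set $y+\{v_y<h\}$ contains the cone with vertex $z$ over $y+S_h(y)\cap\nu^\perp$. By Lemma \ref{lem:sections} with $\Gamma=\{y\}$, the part of this cone in a fixed ball around $z$ has volume at least $c_\eps h^{(d-1)(1/2+\eps)}$. This contradicts (F1).

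So $v$ is strictly convex in $F$, and contact sets meeting $K$ lie in $K$. Since the components of $K$ are strictly convex, $v$ is bent on $\partial K$. All these contact sets are bounded, so their slopes lie in $E$: a slope in $\partial E$ would give a contact set containing a ray.

Conversely, let $x\in E$. If $\partial u(x)$ met $\partial F_0$, it would do so at an extreme point $y$. With $n$ an outer normal to $F_0$ at $y$, we would have $x+sn\in\partial v(y)$ for small $s>0$, contradicting Lemma \ref{lem:loc}. Hence $E$ is the disjoint union of $\nabla v(F)$ and $\Sigma=\nabla v(\partial K)$. We conclude by (F4).
\end{proof}

From now on \eqref{eq:apriori} holds uniformly on $\partial K$. If $y^\pm\in\partial u(x)$ and $\bar y^\pm\in\partial u(\bar x)$, monotonicity applied to the pairs $(\bar y^+,y^-)$ and $(\bar y^-,y^+)$ gives
\begin{equation}\label{eq:cone}
 |(\bar x-x)\cdot(y^+-y^-)|\le|\bar x-x|\big(|\bar y^+-y^+|+|\bar y^--y^-|\big).
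\end{equation}
The proof of the criterion uses an even reflection, as in \cite{C96,CLW}.

\begin{proof}[Proof of Theorem \ref{theo:crit}]
Let $\partial u(x_0)=[y_0^-,y_0^+]$, where possibly $y_0^-=y_0^+$.

\step1{The sections see a half-space} At $y_0^\pm$, every limit of $q$ as $h\to0$ vanishes on $\{z_d=0\}$, and so is a bounded multiple of $z_d^2$. The limits of $\tilde v$ are thus cylindrical solutions. By \eqref{eq:q} and \eqref{eq:doubling}, $\limsup_{h\to0}\kappa(y_0^\pm,\vt h)\les\vt^\beta$ for every $\vt$. Hence $\kappa(y_0^\pm,h)\to0$.

Fix $c_1$ with $2c_1S_h(y)\subset Z_h(y)-y$. If $h$ and $\kappa(y,h)$ are small, $\tilde v$ is close to a cylindrical solution with $q=0$. By Lemma \ref{lem:cyl} and compactness, there is $c_0>0$ such that in this case $S_{c_0h}\subset\frac12S_h$ and
\begin{equation}\label{eq:strict}
 v(y+\zeta)+v(y+\zeta')-2v\big(y+\tfrac{\zeta+\zeta'}2\big)\ge c_0h
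\end{equation}
for all $\zeta\in c_0S_h$ and all $\zeta'\in\partial(c_1S_h)$ with $\nu\cdot\zeta'\le c_0t$. The last restriction holds automatically if $y+\zeta'\in\overline F$.

Let $\kappa_0$ and $h_0$ be small. We call $(y,h)$ {\it good} if $\kappa(y,h')\le\kappa_0$ for all $h'\in[h,h_0]$. In this case the diameter of $S_{h'}$ decays like a power of $h'$ in this range. Together with \eqref{eq:strict} for $\zeta=0$, this yields an exponent $\gamma_0>0$, depending only on $c_0$, such that
\begin{equation}\label{eq:growth}
 |\zeta|\le C(h_0)(v_y(\zeta)+h)^{\gamma_0}\qquad\text{if }\zeta\in c_1S_{h_0}(y),\ y+\zeta\in\overline F .
\end{equation}

\step2{Contact sets are long} Let $R\ge1$ and $\eta>0$ be given, and let $\kappa_0$ be small in terms of them. Let $(y,h)$ be good. We claim that no contact set $\mathcal C\subset K\cap(y+c_1S_{h_0})$ contains a point $y+\zeta$ with $\zeta\in RS_h$ and $\nu\cdot\zeta\ge\eta\,t(y,h)$.

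Otherwise, let $h'\in[h,h_0]$ be minimal with $\mathcal C\subset y+c_1\overline{S_{h'}}$. The extreme points of $\mathcal C$ lie on $\partial K$, so all points of $\mathcal C$ have height $\les\kappa_0t(y,h')$. By \eqref{eq:nest}, $h'/h\ges\eta/\kappa_0$. For small $\kappa_0$ this gives $\zeta\in c_0S_{h'}$. By minimality, $\mathcal C$ also meets $y+\partial(c_1S_{h'})$. This contradicts \eqref{eq:strict} at height $h'$.

By the upper semicontinuity of $\partial u$, the claim rules out $y_0^-=y_0^+$. So $\partial u(x_0)$ is a chord of $K$, transversal to $\partial K$ at both ends. For $x$ in a small neighborhood of $x_0$, the extreme points of $\partial u(x)$ are as close as we wish to $\{y_0^-,y_0^+\}$. We call $x$ {\it long} if there is one near each of these two points.

\step3{Reflection} Let $x$ be long, with such extreme points $y^\pm$. Assume that $(y^+,h)$ and $(y^-,h)$ are good, and that $h\le h_1$, where $h_1$ is small in terms of all the previous parameters. We work at $y=y^-$; the other end is symmetric. Let $e=y^+-y^-$. Since $v_y=0$ on $[0,e]$, \eqref{eq:strict} shows that this segment leaves $c_1S_h$ at a height $\ge c_0t$. We may therefore choose $Ae_d$ parallel to $e$. Put $\hat v=h^{-1}v_y(A\,\cdot)$. By Step 1, $\hat v$ is Lipschitz on any fixed ball $B_R$.

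Let $\bar x$ be a slope of $v$ at a point $y+Az$ with $z\in B_R$ and $z_d=\eta$. By Step 2, $\bar x$ is long. The tangential part of $\bar x-x$ is at most $C_\eps h^{1/2-\eps}$, by \eqref{eq:apriori}. By \eqref{eq:cone} and transversality, the same bound holds for $|\bar x-x|$. The extreme points $\bar y^\pm$ of $\partial u(\bar x)$ satisfy $v_{y^\pm}(\bar y^\pm-y^\pm)\les|\bar x-x|$, so \eqref{eq:growth} gives $|\bar y^\pm-y^\pm|\le h^{\gamma_0/3}$. Using \eqref{eq:cone} again and $|Ae_d|\le C_\eps h^{1/2-\eps}$, we obtain
\begin{equation}\label{eq:neumann}
 |\partial_d\hat v|\le h^{\gamma_0/4}\le\eta\qquad\text{on }B_R\cap\{z_d=\eta\}.
\end{equation}
Let $v^*$ be the even reflection across $\{z_d=\eta\}$ of the restriction of $\hat v+\eta(\eta-z_d)$ to $\{z_d\le\eta\}$. It is convex by \eqref{eq:neumann}. By \eqref{eq:strict}, the set $\{v^*<c_0/2\}$ is normalized, and we fix $R$ so that it lies in $B_{R/2}$. On this set $\|\mu_{v^*}-a\,dz\|\les\eta$. By (F2) and (F3), there is $w$ with
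\begin{equation}\label{eq:approx}
 |\hat v-w|\les\eta^{1/d}\ \text{ in }B_c\cap\{z_d\le\eta\},\qquad\nabla^2w\sim Id,\quad|\nabla^3w|\les1\ \text{ in }B_c .
\end{equation}
Since $v^*\ge0$ almost vanishes at the origin, $|w(0)|+|\nabla w(0)|\les\eta^{1/(2d)}$. In view of \eqref{eq:vol}, given $\vt_0$ we can choose $\eta$ such that $S_{\vt h}\sim\sqrt\vt S_h$ for $\vt\in[\vt_0,1]$. In particular, with $C_0$ independent of $\vt_0$,
\begin{equation}\label{eq:improve}
 \kappa(y^\pm,\vt h)\le C_0\sqrt\vt\,\kappa(y^\pm,h).
\end{equation}

\step4{Iteration} Choose $\vt_0$ small in terms of $C_0$, and then $\eta,\kappa_0,h_0,h_1$ in this order. By Step 1 and \eqref{eq:engulf}, we can arrange that $\kappa(y^\pm,\cdot)\le\kappa_0/C_0$ on $[h_1,h_0]$ for all long $x$ close to $x_0$. Iterating \eqref{eq:improve}, we find that $(y^\pm,h)$ is good for all $h$, and that $\kappa$, $D$ and $h|A^{-1}|$ are $O(h^{1/3})$. By \eqref{eq:growth}, $\partial u(x)$ is the segment $[y^-,y^+]$.

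Along every line near $x_0$ parallel to $e_0=y_0^+-y_0^-$, the multivalued function $e_0\cdot\partial u$ is monotone and passes from about $e_0\cdot y_0^-$ to about $e_0\cdot y_0^+$. So the line contains a long point. By \eqref{eq:cone}, the long points near $x_0$ form a Lipschitz graph over $e_0^\perp$. The maps $x\mapsto y^\pm$ from this graph to $\partial K$ are continuous and injective. By invariance of domain, they cover neighborhoods of $y_0^\pm$ in $\partial K$. Hence every point of $\Sigma$ near $x_0$ is long.

\step5{Conclusion} Step 2 is now no longer needed, and Step 3 applies with $\eta$ equal to a small power of $h$. By \eqref{eq:approx} there are $\gamma_1>0$ and quadratic forms $Q_h$ with $\{Q_h<h\}\sim S_h(y)$ such that
\[
 |v_y-Q_h|\les h^{1+\gamma_1}+h^{-1/2}Q_h^{3/2}\qquad\text{on }(\overline F-y)\cap\{Q_h<ch\}.
\]
Evaluating on $\{Q_h=h^{1+\gamma_1/2},\ \nu\cdot\zeta\le0\}$ gives $|Q_h-Q_{h/2}|\les h^{\gamma_1/4}Q_h$. So $Q_{2^{-k}}$ converges to a positive definite form $Q$, and $|v_y-Q|\les|\zeta|^{2+\gamma}$ on $\overline F-y$ for some $\gamma>0$. This is uniform in $y\in\partial K$ near $y_0^\pm$. Interpolating with the interior estimates (F4) and decreasing $\gamma$, we get $v\in C^{2,\gamma}(\overline F)$ near $y_0^\pm$, with $\nabla^2v>0$.

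Thus $u$ is $C^{2,\gamma}$ up to $\Sigma$ from each side. The two extensions have different gradients and agree on $\Sigma$, which is therefore a $C^{2,\gamma}$ hypersurface.

Finally assume that the data are smooth and that $v\in C^{k,\gamma}(\overline F)$ near $y_0^\pm$, $k\ge2$. Then $\Sigma=\{\Psi=0\}$, where $\Psi\in C^{k,\gamma}$ is the difference of the two extensions. The boundary condition $\Psi(\nabla v)=0$ on $\partial K$ is oblique, because $\nabla\Psi=y^+-y^-$. Schauder estimates for tangential difference quotients \cite[Chap. 6]{GT} give $v\in C^{k+1,\gamma}$, and we conclude by induction.
\end{proof}

We turn to the degenerate points. The {\it cost} of a family of balls of radii $r_i$ is $\sum_ir_i^{d-1}$. Measuring a section by the cost of its image under $\nabla v$, as in Step 1 below, follows \cite{CLLLW}.

\begin{proposition}\label{prop:cover}
There is $\delta_0(d,\alpha)>0$ with the following property. Let $\kappa_0>0$ and
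\[
 \D_\tau:=\{y\in\partial K\ :\ b_1(y,\tau)^2\ge\kappa_0t(y,\tau)\}.
\]
For small $\tau$, the set $\nabla v(\D_\tau)$ is covered by balls of radii at least $\tau^2$ with total cost at most $\tau^{\delta_0}$.
\end{proposition}
\begin{proof}
Constants may depend on $\kappa_0$ and on an arbitrarily small $\eps>0$. We use three heights $\tau<h<H$, given by
\[
 \vt:=\tau^{\alpha/(140d)},\qquad r:=\vt^{\beta/(100d)},\qquad h:=\tau/r^3,\qquad H:=h/\vt .
\]
With $\sigma:=1/(100d)$ we have $H\le\tau^{1-\sigma}$. For $d=2$, the variable $z''$ is absent and Steps 2 and 4 are void.

\step1{Coverings} Fix a small constant $\eps_0$. For any small height $k$, let
\[
 P_k(y):=\partial K\cap(y+\eps_0S_k(y)),\qquad m(y,k):=k^{d/2}/t(y,k).
\]
Given a subset of $\partial K$, take a maximal family of its points $y_j$ for which the sets $y_j+\eps_1S_k(y_j)$ are disjoint. If $\eps_1$ is a small multiple of $\eps_0$, the sets $P_k(y_j)$ cover the subset, by \eqref{eq:engulf}. We call this a {\it $k$-covering}. Since $D^2\les t$, the set $y+S_k(y)$ lies within distance $Ct$ of $\partial K$. Sorting the $y_j$ according to the dyadic size of $t$ and comparing volumes, we get
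\begin{equation}\label{eq:sum}
 \sum_jm(y_j,k)\les|\log k| .
\end{equation}
By \eqref{eq:engulf}, $\nabla v(P_k(y))$ lies in a convex set of volume $\sim k^{d/2}$ which contains a ball of radius $k/D$. It is thus covered by balls of this radius at a cost
\begin{equation}\label{eq:cost}
 \les m(y,k)\,\frac{Dt}k .
\end{equation}
For $y\in\D_\tau$, \eqref{eq:apriori} gives at height $\tau$
\begin{equation}\label{eq:degenerate}
 D\sim b_1\sim\sqrt t,\qquad Dt\les\tau^{1-\eps}.
\end{equation}

\step2{Two long tangential axes} If $y\in\D_\tau$ and $b_2(y,\tau)\ge\tau^{1/2-\sigma}$, then $Dt\les\tau^{1+\sigma-\eps}$ by \eqref{eq:product}, \eqref{eq:apriori} and \eqref{eq:degenerate}. A $\tau$-covering of these points has cost $\les\tau^{\sigma/2}$.

Let $\D'$ be the set of the other points of $\D_\tau$. We take an $H$-covering and an $h$-covering of $\D'$, and assign each center $y_j$ of the latter to a center $y^0$ of the former with $y_j\in P_H(y^0)$.

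\step3{Approximation by a cylinder} Fix $y^0$. At height $\tau$, \eqref{eq:product} gives $t^{3/2}\sim tb_1\ges\tau^{1.01}$. By \eqref{eq:nest}, \eqref{eq:apriori} and \eqref{eq:degenerate}, we have at height $H$
\[
 D\le\tau^{1/7},\qquad\frac{b_2}{\sqrt t}\le\tau^{1/7},\qquad H|A^{-1}|\les\frac Ht+\frac{H}{b_{d-1}\sqrt t}\le\tau^{1/7}.
\]
We work in the coordinates of the normalization $\tilde v$ at $(y^0,H)$. Let $q_0(\pi z)=q(z_1,0,z_d)$, $\theta=q_0\circ\pi-z_d$ and $G=\{\theta>0\}$, and let $w$ be the corresponding cylindrical solution on $\Omega$. Note that $|q-q_0\circ\pi|\les\tau^{1/7}$ and $\tau^{\alpha/(7d)}=\vt^{20}$. By \eqref{eq:error}, (F2), Taylor's formula and \eqref{eq:q},
\begin{equation}\label{eq:close}
 \sup_\Omega|\tilde v-w|+\Big\|\frac{\varphi(y^0+A\,\cdot)}t-\theta\Big\|_{C^1(\Omega)}\les\vt^{20},\qquad|Az|^2\les t\big(q_0(\pi z)+\vt^{20}|z|^2\big).
\end{equation}
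Every point of $P_H(y^0)$ is thus within $C\vt^{20}$ of a point of $\partial G$. The sections of $\tilde v$ and $w$ at these two points are comparable for all heights above $\vt^2$. In particular \eqref{eq:doubling} holds for $v$ in this range. We write $z_j\in\partial G$ for the point associated with $y_j$.

\step4{The energy estimate} Let $\tilde w$ vanish on $\partial\Omega$ and solve $\det\nabla^2\tilde w=\chi(\theta)$. Here $0<\chi\le a$ is smooth, equal to $a$ on $[0,\infty)$, and such that $\int_{\Omega\setminus G}\chi(\theta)\le\vt^{20d}$. Then $\tilde w$ is smooth and $|\tilde w-w|\les\vt^{20}$. Put
\[
 M:=\nabla^2\tilde w,\qquad\omega:=\det\nabla^2_{z''}\tilde w,\qquad g:=\log\omega .
\]
We claim that
\begin{equation}\label{eq:jacobi}
 M^{-1}:\nabla^2g\ge\tfrac1d\,\nabla g\cdot M^{-1}\nabla g .
\end{equation}
After a linear change of variables preserving $Y$, we may assume $M=Id$ at the given point. Let the indices $i,k$ run over $\{2,\dots,d-1\}$, and $l,n$ over $\{1,d\}$. Differentiating the equation once and twice in $z_i$ gives $\Delta\tilde w_i=0$ and $\Delta\tilde w_{ii}=|\nabla^2\tilde w_i|^2$. Therefore
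\[
 \Delta g=\sum_i\Delta\tilde w_{ii}-\sum_{i,k}|\nabla\tilde w_{ik}|^2=\sum_{i,k,l}\tilde w_{ikl}^2+\sum_{i,l,n}\tilde w_{iln}^2 .
\]
Since $g_l=\sum_i\tilde w_{iil}$ and $g_k=-\sum_l\tilde w_{llk}$, \eqref{eq:jacobi} follows from the Cauchy--Schwarz inequality.

The matrix $\cof M$ is divergence free. It is bounded in $L^1(\frac34\Omega)$ because $\tilde w$ is convex and bounded. Multiplying \eqref{eq:jacobi} by $\det M$ and by the square of a cut-off function, and integrating by parts, we obtain
\begin{equation}\label{eq:energy}
 \int_{\frac12\Omega}\nabla g\cdot\cof M\,\nabla g\les1 .
\end{equation}
Let $\mathcal E_j$ be the integral of the same quantity over $z_j+\Lambda S_\vt(z_j)$, where the sections are those of $w$ and $\Lambda$ is a large constant. These sets have bounded overlap, by \eqref{eq:doubling}, \eqref{eq:engulf} and the disjointness in Step 1. So the number of $j$ with
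\begin{equation}\label{eq:large}
 \mathcal E_j>\vt^{d/2-1+\beta/2}
\end{equation}
is $\les\vt^{1-d/2-\beta/2}$. By \eqref{eq:doubling}, $t(y_j,h)\ges\vt^{1-\beta}t(y^0,H)$, that is, $m(y_j,h)\les\vt^{d/2-1+\beta}m(y^0,H)$. By \eqref{eq:nest} and \eqref{eq:degenerate}, $Dt/h\les r^{-3}\tau^{-\eps}$ at $(y_j,h)$. Using \eqref{eq:cost}, and summing over $y^0$ with \eqref{eq:sum}, the images of all the sets $P_h(y_j)$ which satisfy \eqref{eq:large} are covered at a cost
\[
 \les\vt^{\beta/2}r^{-3}\tau^{-2\eps}\le r .
\]

\step5{Reduction to the plane} Fix $j$ for which \eqref{eq:large} fails, and write from now on $t=t(y_j,h)$. Choose a linear map $A'$ with $A'B_1\sim S_\vt(z_j)$ and $A'Y=Y$, such that $\theta(z_j+A'\cdot)$ is a positive multiple of a function $\hat\theta=\hat q\circ\pi-z_d$. From each of $\tilde v$ and $\tilde w$ subtract the tangent plane of $w$ at $z_j$, divide by $\vt$, and compose with $z_j+A'\cdot$. Call the results $\hat v$ and $\hat w$, and put $\hat A=AA'$. Since $|(A')^{-1}|\les\vt^{-1}$, \eqref{eq:close} gives on every fixed ball
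\begin{equation}\label{eq:close2}
 |\hat v-\hat w|+\|\hat\varphi-\hat\theta\|_{C^1}\le r^{20},\qquad|\hat A\zeta|^2\les t\big(\hat q(\pi\zeta)+r^{20}|\zeta|^2\big).
\end{equation}
Here $\hat\varphi$ is $\varphi$ in the new coordinates, divided by a number $\sim t$. Also $|\hat q|\les\kappa(y_j,h)+1\les1$.

By \eqref{eq:doubling} and (F3), $\hat w$, $\nabla\hat w$ and $\nabla^2_{z''}\hat w$ are bounded on every fixed ball. By \eqref{eq:vol}, $\hat w\ge1$ on $Y\cap\partial B_R$ for some $R\sim1$. Hence for $\xi\in\R^{d-2}$ with $|\xi|\le2c$ and for $|\pi z|\le c$, the minimum
\[
 \hat W_\xi(\pi z):=\min_{|z''|\le R}\big(\hat w(z)-\xi\cdot z''\big)
\]
is attained in the interior. Let $U=\{|\pi z|<c,\ |z''|<R\}$ and $U^+=U\cap\{\hat\theta>0\}$, which is a Lipschitz domain. We choose $\Lambda$ in Step 4 so large that $A'U\subset\Lambda S_\vt(z_j)$.

Let $\hat\omega=\det\nabla^2_{z''}\hat w$. The energy scales by a factor $\sim\vt^{d/2-1}$, and $\int_U|\nabla^2\hat w|\les1$. So the Cauchy--Schwarz inequality gives
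\[
 \int_{U^+}|\nabla\log\hat\omega|\les\vt^{\beta/4}=r^{25d}.
\]
Since $\hat\omega\les1$, Poincar\'e's inequality provides a constant $\bar\omega$ with $\int_{U^+}|\hat\omega-\bar\omega|\les r^{25d}$. We have $\bar\omega\sim1$, because for each $\pi z$ the image of $\nabla_{z''}\hat w$ contains a ball of radius $2c$.

Write $\det\nabla^2\hat w=\hat\chi(\pi z)$. Then $\det\nabla^2\hat W_\xi=\hat\chi/\hat\omega$ by Schur's formula, and $d\xi=\hat\omega\,dz''$. Since the integral of $\hat\chi$ over $U\setminus U^+$ is negligible,
\[
 \int_{|\xi|<2c}\int_{B_c}\Big|\det\nabla^2\hat W_\xi-\frac{\hat\chi}{\bar\omega}\Big|\le\int_U\hat\chi\Big|1-\frac{\hat\omega}{\bar\omega}\Big|\les r^{25d}.
\]
Cover $\{|\xi|\le c\}$ by a grid of cubes of side $r^{10}$. Each cube contains a $\xi$ for which the inner integral is at most $r^{20}$. Solve the Dirichlet problem on the disc $B_c$ with the boundary values of this $\hat W_\xi$. By (F2) we obtain, for each cube, a planar solution $W$ associated with $\hat\theta$ such that for all $\xi$ in the cube,
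\begin{equation}\label{eq:slices}
 |V_\xi-W|\les r^{10},\qquad\text{where}\quad V_\xi(\pi z):=\min_{|z''|\le R}\big(\hat v(z)-\xi\cdot z''\big).
\end{equation}

\step6{The gain from the planar problem} Let $y\in\D_\tau\cap P_h(y_j)$. Let $z$ be this point in the new coordinates, and let $x=\nabla\hat v(z)$. The bounds on $\hat w$ and \eqref{eq:close2} give $|x''|\les\sqrt{\eps_0}$. So for small $\eps_0$ the point $\xi=x''$ lies in one of the cubes. Let $W$ be the corresponding planar solution, and choose $\bar z\in\{\hat\theta=0\}\subset\R^2$ within $Cr^{20}$ of $\pi z$. The minimum defining $V_\xi(\pi z)$ is attained at $z''$, and $\pi x\in\partial V_\xi(\pi z)$.

Write $t_W=t_W(\bar z,2r^3)$. By Proposition \ref{prop:planar}, $t_W\ges r^2$. By \eqref{eq:slices}, every vector of the section $S_{2r^3}(\bar z)$ of $W$ is the projection of a bounded vector $\zeta$ with $\hat v_z(\zeta)\le3r^3$. Take one which points into $\{\hat\theta>0\}$ and almost realizes $t_W$. Then \eqref{eq:close2} and \eqref{eq:vol} give
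\begin{equation}\label{eq:depth}
 t(y,\tau)\ges t\,t_W\ges t\,r^2 .
\end{equation}
Conversely, if $\hat A\zeta\in S_\tau(y)$, then $\zeta$ is small by \eqref{eq:doubling}, and $\pi\zeta\in S_{2r^3}(\bar z)$ by \eqref{eq:slices}. As $y\in\D_\tau$, we can choose $\zeta$ with $|\hat A\zeta|^2\ges t(y,\tau)$. By \eqref{eq:close2} and \eqref{eq:depth}, $\hat q(\pi\zeta)\ges t_W$. This shows that $\kappa_W(\bar z,2r^3)\ges1$.

Hence $\pi x$ belongs to the set $X$ of Proposition \ref{prop:planar}. For each cube, the possible values of $\pi x$ are thus covered by $Cr^{-1/2}$ discs of radius $r^{3/4}$. The set of all these points $x$, enlarged by $r^{3/4}$ in $\pi x$ and by $r^{10}$ in $x''$, therefore has volume $\les r$.

We return to the original slopes through the map $h\hat A^{-T}$, whose determinant is $\sim h^{d/2}$. By \eqref{eq:close2}, the image of the enlarged set contains the $\varrho$-neighborhood of $\nabla v(\D_\tau\cap P_h(y_j))$, where $\varrho=cr^{3/4}h/\sqrt t$. So $\nabla v(\D_\tau\cap P_h(y_j))$ is covered by balls of radius $\varrho$ at a cost
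\[
 \les\frac{h^{d/2}r}\varrho\sim r^{1/4}\,m(y_j,h)\,\frac{t^{3/2}}h\les r^{1/4}\tau^{-\eps}m(y_j,h).
\]
In the last inequality we used \eqref{eq:depth} and \eqref{eq:degenerate}. Summing with \eqref{eq:sum} and adding the costs from Steps 2 and 4, the total is $\les\tau^{\sigma/2}+r+r^{1/4}\tau^{-2\eps}$. For small $\eps$ and $\tau$, this is at most $r^{1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Lemma \ref{lem:contact}, $\Sigma$ is compact and $T$ is a diffeomorphism of $E\setminus\Sigma$ onto $F$. Regular points form a relatively open subset of $\Sigma$, so $\Sigma_0$ is compact. Smoothness at regular points was shown at the end of the proof of Theorem \ref{theo:crit}.

The set where $\dim\partial u\ge2$ has dimension at most $d-2$, see \cite{AAC}. By Theorem \ref{theo:crit}, every other point of $\Sigma_0$ is the image under $\nabla v$ of a degenerate point. By \eqref{eq:nest}, a degenerate point belongs to $\D_\tau$ for some rational $\kappa_0>0$ and infinitely many dyadic $\tau$. Let $\delta=\delta_0/4$. The balls of Proposition \ref{prop:cover} satisfy $\sum_ir_i^{d-1-\delta}\le\tau^{\delta_0/2}$, which is summable over dyadic $\tau$. Hence $\dim_{\mathcal H}\Sigma_0\le d-1-\delta$.

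It remains to consider the points $x$ for which $\partial u(x)=[y,y']$ with $y\ne y'$ and $y$ degenerate. Split them into countably many sets $J$, on each of which $(y,y')$ varies so little that, by \eqref{eq:cone} and transversality, $|x-\bar x|$ is controlled by the component of $x-\bar x$ tangent to $\partial K$ at $y$. Take a $\tau$-covering of those endpoints $y$ which come from $J$ and lie in $\D_\tau$. By \eqref{eq:engulf}, the points of $J$ coming from one set $P_\tau(y_j)$ are covered by $C\prod_i(b_1/b_i)$ balls of radius $\varrho=\tau/b_1\le\tau^{1/3}$. By \eqref{eq:product}, the cost of these balls is
\[
 \les\prod_{i=1}^{d-1}\frac\tau{b_i}\sim m(y_j,\tau)\,\frac{t^2}\tau .
\]
By \eqref{eq:degenerate}, $t^2\les b_1(\tau^{1-\eps}/b_1)^{3/2}$, that is, $t^2/\tau\les\tau^{-2\eps}\varrho^{1/2}$. For $s>0$, the sum of the radii raised to the power $d-\frac32+s$ is therefore $\les\tau^{s/3-3\eps}$. This is summable over dyadic $\tau$ if $\eps$ is small, which proves the bound $d-\frac32$.
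\end{proof}

\end{document}
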